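\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\RS}{\mathfrak S}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Lloc}{L^1_{\rm loc}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Optimal analytic continuation by type I Hermite--Pad\'e polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a germ at infinity that continues along every path avoiding a compact set of capacity zero. The type I Hermite--Pad\'e polynomials of degree $n$ for $1,f,\dots,f^s$ are computed from $N=(n+1)(s+1)-1$ Laurent coefficients of $f$ and define an algebraic equation
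$$
Q_{n,0}(z)+Q_{n,1}(z)w+\dots+Q_{n,s}(z)w^s=0 .
$$
We prove that its roots recover $f$ on the whole Riemann surface of $f$. As $n\to\infty$ and then $s\to\infty$, the $N$-th root of the error tends to $e^{-G}$ outside small exceptional sets. Here $G$ is the Green function of that surface, and $G=+\infty$ if the surface is parabolic. No method that uses $N$ coefficients has a better rate for all functions on the surface, even if the surface is known in advance.
\end{abstract}

\section{Introduction and main results}

\subsection{Type I Hermite--Pad\'e polynomials and algebraic approximants}

Let
\begin{equation}\label{series}
f(z)=\sum_{k=0}^\infty \frac{c_k}{z^k}
\end{equation}
be holomorphic at infinity, and let $n,s\ge1$. The \emph{type I Hermite--Pad\'e (HP) polynomials} of the system $(1,f,\dots,f^s)$ are polynomials $Q_{n,0},\dots,Q_{n,s}$ of degree at most $n$, not all zero, whose \emph{remainder} satisfies
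\begin{equation}\label{HP}
R_{n,s}(z):=\sum_{k=0}^sQ_{n,k}(z)f(z)^k=\mathcal O\left(\frac1{z^{sn+s}}\right),\quad z\to\infty .
\end{equation}
These are
$$
N=(n+1)(s+1)-1
$$
homogeneous linear equations in $N+1$ unknowns, and they involve only $c_0,\dots,c_{N-1}$. We take any solution, scaled so that the largest modulus of a coefficient is $1$. The roots $w$ of
$$
P_{n,s}(z,w):=\sum_{k=0}^sQ_{n,k}(z)w^k
$$
are the \emph{algebraic HP approximants} of $f$. For $s=1$ this is the diagonal Pad\'e approximant, and for $s=2$ it is Shafer's quadratic approximant.

Throughout, we assume that $f$ continues meromorphically along every path in $\overline\C\setminus\cA$, where $\cA\subset\C$ is a nonempty compact set of capacity zero. Nothing is assumed about the nature of the singularities. The germs obtained by continuation form the Riemann surface of $f$, an unramified covering
$$
\pi:\RS\to\overline\C\setminus\cA .
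$$
We write $o\in\RS$ for the germ \eqref{series}, $z=\pi(\zeta)$ for $\zeta\in\RS$, and $\RS^*=\RS\setminus\pi^{-1}(\infty)$. If $\RS$ is hyperbolic, $G$ denotes its Green function with pole at $o$. Both $f$ and $R_{n,s}$ are single-valued on $\RS$. The error of the approximants at $\zeta$ is
$$
\err_{n,s}(\zeta)=\inf\{|w-f(\zeta)|:\ P_{n,s}(z,w)=0\}.
$$
We ask on how much of $\RS$ this error tends to zero, and how fast.

For $s=1$ the answer is Stahl's theorem \cite{Stahl}. Pad\'e approximants recover one sheet of $\RS$, at the rate $e^{-Ng}$, where $g$ is the Green function of an extremal plane domain. For $s\ge2$, Nuttall \cite{Nuttall} conjectured that an auxiliary $(s+1)$-sheeted surface governs the asymptotics. Mart\'{\i}nez-Finkelshtein, Rakhmanov and Suetin \cite{MRS} proposed a programme of this kind for the semiclassical functions
\begin{equation}\label{semi}
f(z)=\prod_{j=1}^p(z-a_j)^{\alpha_j},\qquad \sum_{j=1}^p\alpha_j=0,
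\end{equation}
and carried it out for $s=p=2$. For an algebraic function of degree $s+1$, HP polynomials and their generalizations recover $s$ of the sheets under a connectedness condition \cite{KPSC,Komlov}.

Suetin \cite{Suetin} proposed HP polynomials as a constructive form of Weierstrass continuation. Ikonomov and Suetin \cite{IS} proved, for a model family of functions of degree four, that the rate of the rational HP approximants per coefficient improves as $s$ goes from $1$ to $2$ to $3$. Algebraic approximants of growing degree have long been used in computations \cite{DT}. We know of no earlier theorem by which they reach arbitrary sheets of a general infinitely-valued function.

A benchmark was set by Costin and Dunne \cite{CD}. Suppose that $f$ lives on a \emph{known} simply connected surface, mapped onto the unit disc by $\psi$ with $\psi(o)=0$. Then re-expansion in powers of $\psi$ gives the error $|\psi|^N=e^{-NG}$, and this is optimal. We show that HP approximants attain this rate with no information on the surface or on the singular points.

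As usual in Pad\'e theory, we allow exceptional sets. A statement depending on $n$ and $\zeta$ holds \emph{essentially on} a compact set $K\subset\RS^*$ if the projection of the part of $K$ where it fails can be covered by discs whose sum of radii tends to $0$ as $n\to\infty$.

\begin{theorem}\label{T1}
Let $\RS$ be hyperbolic, let $K\subset\RS^*$ be compact, and let $0<\varepsilon<\frac12\min_KG$. There is $s_0$ such that, for every $s\ge s_0$, the following statements hold essentially on $K$.
\begin{itemize}
\item[(i)] $\bigl|\frac1N\log|R_{n,s}(\zeta)|+G(\zeta)\bigr|<\varepsilon$.
\item[(ii)] The polynomial $P_{n,s}(z,\cdot)$ has exactly one root, counted with multiplicity, in the disc $|w-f(\zeta)|<e^{-\varepsilon N}$, and
$$
e^{-(G(\zeta)+\varepsilon)N}\le\err_{n,s}(\zeta)\le e^{-(G(\zeta)-\varepsilon)N}.
$$
\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
Let $\RS$ be parabolic, let $K\subset\RS^*$ be compact, and let $T>0$. There is $s_0$ such that, for every $s\ge s_0$, we have $\err_{n,s}\le e^{-TN}$ essentially on $K$.
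\end{theorem}

Since the root in Theorem~\ref{T1} is isolated, it can be identified from the data.

\begin{corollary}\label{C1}
Let $\RS$ be hyperbolic and $\varepsilon>0$. Let $\Gamma\subset\C\setminus\cA$ be a polygonal path starting at a point $z_0$ of the open domain of convergence of \eqref{series}. There are $\delta>0$ and $s_0$ such that for $s\ge s_0$ the following holds for all $b\in\C$, $|b|<\delta$, outside a set whose area tends to $0$ as $n\to\infty$. The root of $P_{n,s}(z_0+b,\cdot)$ closest to $\sum_{k<N}c_k(z_0+b)^{-k}$ continues analytically along $\Gamma+b$, and stays within $e^{-(G-\varepsilon)N}$ of the continuation of $f$.
\end{corollary}

The rate cannot be improved. The next statement is a variant of the lower bound of \cite{CD} for surfaces of any topological type.

\begin{proposition}\label{P1}
Let $\RS$ be hyperbolic, $\zeta\in\RS^*$, and let $T_N:\C^N\to\C$ be arbitrary maps. There is a holomorphic function $F$ on $\RS$ whose Laurent coefficients $c_k$ at $o$ satisfy
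$$
\limsup_{N\to\infty}|F(\zeta)-T_N(c_0,\dots,c_{N-1})|^{1/N}\ge e^{-G(\zeta)}.
$$
\end{proposition}

\begin{remark}
For the functions \eqref{semi} with $p=2$ the surface is parabolic. If $p\ge3$ and $1,\alpha_1,\dots,\alpha_{p-1}$ are linearly independent over $\mathbb Q$, then $\RS$ is the maximal abelian covering of the $p$ times punctured sphere. It admits a nonconstant holomorphic map to the corresponding covering for three punctures, which is hyperbolic \cite{LM,MS}. So Theorem~\ref{T1} applies.
\end{remark}

\begin{remark}
The limit in $n$ is taken first, and the proof gives no effective bound for $s_0$ or $n$. In the parabolic case we do not prove that the nearest root is isolated. For fixed $s$ we work with limits along subsequences of $n$, and do not need their uniqueness.
\end{remark}

The upper bound for $|R_{n,s}|$ in Theorem~\ref{T1} is essentially the Schwarz lemma. It controls only the product of the distances from $f(\zeta)$ to all $s$ roots, so on its own it loses a factor $s$ in the exponent. The main task is to bound $|\partial_wP_{n,s}|$ from below along the graph of $f$.

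In Section~\ref{s2} we encode the limit $n\to\infty$ by a harmonic map into a space of filtrations. In Section~\ref{s3} we estimate its energy and convert the map into functions on $\RS$ without increasing the energy. In Section~\ref{s4} we let $s\to\infty$ and find that the Green function uses up all the available energy. None is left to make $\partial_wP_{n,s}$ small.

The one deep external input is the regularity theorem for harmonic maps into Euclidean buildings \cite{GS,BDM}. Such maps were used to describe exponential asymptotics of differential equations in \cite{KNPS}. In dimension two, the first assertion of Lemma~\ref{trace} is a lemma of Eremenko and Sodin \cite{ES}. Proposition~\ref{key} builds on the principal partition of a submodular function \cite{Fuj}.

\section{Hermite--Pad\'e polynomials for fixed $s$}\label{s2}

\subsection{Filtrations}

Let $V$ be a vector space of dimension $m$ over a field $\K$. A \emph{filtration} is a function $u:V\to[-\infty,\infty)$ such that
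$$
u(0)=-\infty,\qquad u(c\xi)=u(\xi)\ \ (c\ne0),\qquad u(\xi+\xi')\le\max\{u(\xi),u(\xi')\}.
$$
The subspaces $F_t=\{u\le t\}$ form a finite flag. Hence there is an \emph{adapted} basis $\xi_1,\dots,\xi_m$, for which $u(\sum c_i\xi_i)=\max_{c_i\ne0}u(\xi_i)$. The numbers $u(\xi_i)$ are the \emph{weights} of $u$. Their sum $\tr u$ is the minimum of $\sum u(\xi_i)$ over all bases.

Let $\cB$ be the set of filtrations with finite weights. Any two of them have a common adapted basis, and in such a basis we put $d(u,u')^2=\sum(u(\xi_i)-u'(\xi_i))^2$. With this metric $\cB$ is the product of $\R$ and the cone over the spherical building of flags in $V$. It is a complete Euclidean building \cite{KL}. An apartment consists of the filtrations adapted to one basis, and is isometric to $\R^m$. We have
\begin{equation}\label{metric}
\begin{gathered}
\sup_{\xi\ne0}|u(\xi)-u'(\xi)|\le d(u,u')\le\sqrt m\,\sup_{\xi\ne0}|u(\xi)-u'(\xi)|,\\
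d(u,u')\le\tr u'-\tr u\quad\text{if }u\le u'.
\end{gathered}
\end{equation}

For a subspace $W$ let $\tr_Wu=\tr(u|_W)$. Order an adapted basis by nondecreasing weight, and let $J(W)$ be the set of positions of the last nonzero coordinates of vectors in $W$. Then $|J(W)|=\dim W$, the set $J(W)$ increases with $W$, and Gaussian elimination gives
\begin{equation}\label{pivot}
\tr_Wu=\sum_{i\in J(W)}u(\xi_i)=\max_J\sum_{i\in J}u(\xi_i).
\end{equation}
The maximum is over the index sets of the nonzero Pl\"ucker coordinates of $W$. Therefore
\begin{equation}\label{trlip}
|\tr_Wu-\tr_Wu'|\le\sqrt m\,d(u,u').
\end{equation}
Also $\tr_Wu=T\dim W-\int_{-\infty}^T\dim(W\cap F_t)\,dt$ for large $T$. This gives
\begin{equation}\label{submod}
\tr_{W+W'}u+\tr_{W\cap W'}u\le\tr_Wu+\tr_{W'}u .
\end{equation}
It also shows that for $W'\subsetneq W$ the \emph{slope}
\begin{equation}\label{slope}
\frac{\tr_Wu-\tr_{W'}u}{\dim W-\dim W'}
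\end{equation}
is monotone in $u$. The slope commutes with adding constants, so it is $1$-Lipschitz in $u$. By \eqref{pivot} it is at most $\max_Wu$.

\subsection{Harmonic maps}

A map $h$ from a plane domain to $\cB$ is \emph{harmonic} if it locally minimizes the Dirichlet energy. We use two known results.
\begin{itemize}
\item[(H1)] Harmonic maps are locally Lipschitz. For every Lipschitz map of a closed disc into $\cB$ there is a continuous map with the same boundary values that is harmonic in the open disc. See \cite[Theorems 2.2 and 2.4.6]{KS} and \cite{Ser}.
\item[(H2)] Outside a closed set of Hausdorff dimension zero, each point has a neighbourhood that a harmonic map sends into one apartment. This is the case of a two-dimensional domain in \cite[Theorem 1.1]{BDM}, which extends \cite{GS} to buildings that are not locally finite.
\end{itemize}

\begin{lemma}\label{regular}
Let $h$ be harmonic. Outside a relatively closed countable set, each point has a neighbourhood with the following properties.
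\begin{itemize}
\item[(a)] One basis $\xi_i$ is adapted to all $h_z$, and the functions $h_i=h(\xi_i)$ are harmonic.
\item[(b)] The flag of $h_z$ is constant, or is constant on each of the two sides of an analytic arc.
\end{itemize}
\end{lemma}

\begin{proof}
Property (a) holds off the set $\Sigma$ given by (H2). The coefficients of $\prod_i(y-\partial_zh_i)$ do not depend on the basis. They are holomorphic off $\Sigma$ and locally bounded, so they extend holomorphically by Painlev\'e's theorem. Hence every point outside a discrete set lies in a disc $D$ in which the roots are holomorphic, and any two roots are either identical or nowhere equal.

Each germ $h_i$ at a point of $D\setminus\Sigma$ then extends harmonically to $D$. The unordered collection $H_1,\dots,H_m$ of extensions is locally constant on the connected set $D\setminus\Sigma$, hence constant. By continuity the $H_i$ are the weights throughout $D$.

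The zero set of each difference $H_i-H_j\not\equiv0$ is a nonsingular analytic curve. So is the union of these zero sets, apart from a discrete set of points. On each component of its complement the order of the weights is fixed, so the flag is constant by continuity of $h$ and \eqref{metric}. This proves (b) off a countable set. Two flags have a common adapted basis, so (b) implies (a). Finally, the set where (b) holds is open.
\end{proof}

Put $|\nabla h|^2=\sum|\nabla h_i|^2$. Closed countable sets are removable for locally bounded subharmonic functions. Hence $\tr h$ is harmonic, and each $\tr_Wh$ is subharmonic by \eqref{pivot}. Likewise $|\nabla h|^2$ extends to a subharmonic function, and
\begin{equation}\label{grad}
\Delta\Bigl(\frac12\sum h_i^2\Bigr)=|\nabla h|^2,\qquad
|\nabla h|^2(z)\le\frac1{\pi t^2}\int_{|z'-z|<t}|\nabla h|^2 .
\end{equation}

We call a family of filtrations $\ell_z$ \emph{subharmonic} if each function $z\mapsto\ell_z(\xi)$ is subharmonic or identically $-\infty$.

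\begin{lemma}\label{compare}
Let $\ell$ be subharmonic near a closed disc $\overline D$. Let $h$ be continuous on $\overline D$ and harmonic in $D$. If $\ell\le h$ on $\partial D$, then $\ell\le h$ in $D$.
\end{lemma}

\begin{proof}
Put $\Lambda(z)=\sup_{\xi\ne0}(\ell_z(\xi)-h_z(\xi))$. If $\xi_i$ is adapted to $h_z$, then
$$
\Lambda(z')\le\max_i\bigl(\ell_{z'}(\xi_i)-h_z(\xi_i)\bigr)+d(h_z,h_{z'}),
$$
with equality at $z'=z$. So $\Lambda$ is upper semicontinuous on $\overline D$. Off the countable set of Lemma~\ref{regular} it is locally $\max_i(\ell(\xi_i)-h_i)$, hence subharmonic. By the extended maximum principle $\Lambda\le0$ there. Thus $\ell(\xi)\le h(\xi)$ almost everywhere, and then everywhere by the sub-mean value inequality.
\end{proof}

\begin{lemma}\label{trace}
If $\ell$ is subharmonic in a domain, then $\tr\ell$ is subharmonic or identically $-\infty$. If $\tr\ell$ is a finite constant, then $\ell$ is a harmonic map.
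\end{lemma}

\begin{proof}
Being an infimum of subharmonic functions, $\tr\ell$ is upper semicontinuous. On a closed disc $\overline D$ in the domain put
$$
\ell^L_z(\xi)=\max\Bigl\{-L,\ \sup_{z'\in\overline D}\bigl(\ell_{z'}(\xi)-L|z-z'|\bigr)\Bigr\},\qquad\xi\ne0 .
$$
This is a Lipschitz map into $\cB$. As $L\to\infty$ we have $\ell^L\downarrow\ell$, and hence $\tr\ell^L\downarrow\tr\ell$. Let $h^L$ be harmonic with the boundary values of $\ell^L$. By Lemma~\ref{compare}, $\ell\le h^L$. So the value of $\tr\ell$ at the centre is at most the mean of $\tr\ell^L$ over $\partial D$. Letting $L\to\infty$ proves the first assertion.

For the second we may assume $\tr\ell=0$. By Dini's theorem $\tr\ell^L\to0$ uniformly, and so $d(\ell,h^L)\le\tr h^L\to0$ uniformly. By \eqref{grad} the maps $h^L$ are locally uniformly Lipschitz, so $\ell$ is locally Lipschitz. Now let $h$ be harmonic in a disc with the boundary values of $\ell$ itself. Then $\ell\le h$ and $\tr h=0$, so $\ell=h$ by \eqref{metric}.
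\end{proof}

\subsection{Asymptotics}

From now on $m=s+1$. Fix $r>1$ such that $\cA\subset\{|z|<r/2\}$ and $f$ is holomorphic for $|z|\ge r/2$. The part of $\RS$ over $\{|z|\ge r/2\}\cup\{\infty\}$ is a disjoint union of discs. We call the one containing $o$ the \emph{principal sheet}.

Let $X$ be the universal covering of $\overline\C\setminus\cA$, and $X^*$ its part over $\C$. The branches of $f$ form a countable set $Y$ of meromorphic functions on $X$. A point of $X$ over $z$ identifies $Y$ with the fibre $\pi^{-1}(z)$. Let $\K$ be the countable field generated by $Y$ over $\mathbb Q$, and let $V=\K^m$. For $y\in Y$ and $j\ge0$ put
$$
e_j(y)=\frac1{j!}\frac{d^j}{dw^j}(1,w,\dots,w^s)\Big|_{w=y}\in V .
$$
A \emph{divisor} is a finite set $I$ of pairs $(y,j)$ such that $(y,j)\in I$ implies $(y,i)\in I$ for $0\le i<j$. Let $W_I$ be the span of the corresponding vectors. Hermite interpolation gives
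\begin{equation}\label{hermite}
\dim W_I=|I|\qquad\text{whenever }|I|\le m .
\end{equation}
This is the only algebraic property of the system $(1,f,\dots,f^s)$ that the estimates use.

For $\xi\in V$ the function $Q_n\cdot\xi=\sum_kQ_{n,k}\xi^{(k)}$ is meromorphic on $X^*$, and its poles are cleared by a factor independent of $n$. Since $V$ is countable, every sequence $n\to\infty$ has a subsequence along which, for every $\xi$,
$$
\frac1N\log|Q_n\cdot\xi|\to u(\xi).
$$
Here either $u(\xi)$ is subharmonic and the convergence is in $\Lloc(X^*)$, or $u(\xi)\equiv-\infty$ and the convergence is locally uniform off the poles. The filtration inequalities hold almost everywhere. They hold everywhere, because both sides are subharmonic. Thus $u$ is a subharmonic family of filtrations. We call it a \emph{limit map}.

For a deck transformation $\gamma$ we have $u_{\gamma x}(\xi)=u_x(\xi\circ\gamma)$, and $\xi\mapsto\xi\circ\gamma$ induces an isometry of $\cB$. So the weights of $u$ are functions of $z$. Denote the largest by $U(z)$. For the same reason
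$$
v_j=\max_{i\le j}u(e_i(y))
$$
is a well-defined function on $\RS^*$. Write
\begin{equation}\label{taylor}
P_{n,s}(z,f(\zeta)+t)=\sum_{j=0}^sa_j(\zeta)t^j,\qquad a_0=R_{n,s}.
\end{equation}
Then $v_j$ is the limit of $\frac1N\log\max_{i\le j}|a_i|$, and $v_0\le v_1\le\dots\le v_s=U$.

The function $U$ is also the limit of $\frac1N\log\max_k|Q_{n,k}|$, so it is subharmonic in $\C$. Since $n/N\to1/m$, the normalization and Hartogs' lemma give
\begin{equation}\label{top}
U\le\frac1m\log^+|z|,\qquad\max_{|z|=1}U=0 .
\end{equation}
The Schwarz lemma and \eqref{HP} give
\begin{equation}\label{schwarz}
v_0\le-\frac sm\log|z|+\log r\qquad\text{on the principal sheet, for }|z|\ge r .
\end{equation}

\begin{proposition}\label{limit}
If $f$ has infinitely many branches, then every limit map is a harmonic map into $\cB$, and $\tr u\equiv-m\beta$ with a constant $\beta\ge0$. If $f$ has at most $s$ branches, then $v_0\equiv-\infty$.
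\end{proposition}

\begin{proof}
Let $V'$ be the span of all $e_0(y)$, and let $Z=\{\xi\in V':u(\xi)\equiv-\infty\}$. Both subspaces are invariant under deck transformations. Suppose that $v_0\not\equiv-\infty$, and let $m'=\dim V'/Z$.

The family $u$ descends to $V'/Z$. Its trace there is a function of $z$, and it is finite almost everywhere because $V$ is countable. By Lemma~\ref{trace} and \eqref{top} it extends to a subharmonic function in $\C$. Choosing a basis that contains the vector $e_0$ of the principal sheet, we see from \eqref{top} and \eqref{schwarz} that this function is at most
$$
\frac{m'-m}m\log|z|+\mathcal O(1),\qquad z\to\infty .
$$
Hence $m'=m$ and the trace is constant. It is nonpositive by \eqref{top}, and $u$ is harmonic by Lemma~\ref{trace}.

If there are at most $s$ branches, $m'=m$ is impossible. If there are infinitely many, then $V'=V$, and $v_0\equiv-\infty$ would contradict \eqref{top}.
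\end{proof}

\section{The energy of the limit maps}\label{s3}

In this section $f$ has infinitely many branches and $u$ is a limit map. We put $\sigma=u+\beta$, so that $\tr\sigma=0$, and write $h_i$ for the local harmonic weights of $\sigma$. For $\rho\ge r$ let $\RS_\rho=\pi^{-1}\{|z|\le\rho\}$, a connected bordered surface. Put
$$
\cE(\rho)=\frac1{2\pi}\int_{|z|\le\rho}|\nabla\sigma|^2,\qquad
\cD(q,q')=\frac1{2\pi}\int_\RS\nabla q\cdot\nabla q',\qquad\cD(q)=\cD(q,q).
$$
We write $\cD_\rho$ for the same integral over $\RS_\rho$, and $\av q_\rho$ for the mean of $q$ over the circle $|z|=\rho$ on the principal sheet.

\subsection{Three estimates}

\begin{lemma}\label{upper}
For $\rho\ge r$ we have $\cE(\rho)\le-\av{v_0}_\rho-\beta$.
\end{lemma}

\begin{proof}
Put $t=\log\rho$ and $A(t)=\av{v_0}_\rho+\beta$. The function $A$ is convex, so $A'\le-s/m$ by \eqref{schwarz}. Almost everywhere $\nabla v_0$ is one of the $\nabla h_i$. Since $\sum\nabla h_i=0$, we get $|\nabla\sigma|^2\ge\frac ms|\nabla v_0|^2$. Hence
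$$
\frac{d\cE}{dt}\ge\frac ms(A')^2\ge-A',
$$
and $\cE+A$ is nondecreasing. It is enough to show that a primitive of $\cE+A$ is bounded as $t\to\infty$.

The weights of $\sigma$ add up to zero. So \eqref{top} and \eqref{schwarz} force the smallest weight to be $-\frac sm\log|z|+\mathcal O(1)$, and all the others to be $\frac1m\log|z|+\mathcal O(1)$. For large $|z|$ the smallest weight is therefore simple, hence harmonic, and equals $v_0+\beta$ on the principal sheet. Thus $A'=-s/m$ for large $t$, and the circular mean $B(t)$ of $\frac12\sum h_i^2$ is $\frac m{2s}A^2+\mathcal O(1)$.

The weights are bounded near $\cA$, so the first identity in \eqref{grad} holds in all of $\C$. It gives $B'=\cE$. Therefore $B-\frac m{2s}A^2$ is a bounded primitive of $\cE+A$ for large $t$.
\end{proof}

Put $p_j=U-v_j\ge0$. The pairs $(\zeta,j)$ in one fibre with $p_j(\zeta)>0$ correspond to vectors in the proper subspace $\{u<U\}$. By \eqref{hermite} there are at most $s$ such pairs.

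\begin{lemma}\label{gap}
For every $c>0$ we have $\sum_j\cD(\min\{p_j,c\})\le2c$.
\end{lemma}

\begin{proof}
Let $\theta(t)=\int_0^t(c-\tau)_+\,d\tau$ and $\Theta(z)=\sum_j\sum_{\zeta\in\pi^{-1}(z)}\theta(p_j(\zeta))$. In a neighbourhood as in Lemma~\ref{regular}(b), at most $2s$ terms are not identically zero. Since $0\le\theta'\le c$ and $\Delta p_j\le\Delta U$, we have there
$$
\Delta(2scU-\Theta)\ge\sum_{j,\zeta}|\nabla\min\{p_j(\zeta),c\}|^2 .
$$
The function $2scU-\Theta$ is at most $2c\log^+|z|$. So it extends subharmonically to $\C$, and its Riesz mass is at most $2c$.
\end{proof}

\begin{lemma}\label{lower}
Let $\RS$ be hyperbolic. For any sequence of limit maps with $s\to\infty$,
$$
\liminf_{s\to\infty}\cE(\rho)\ge\av G_\rho-o(1),\qquad\rho\to\infty .
$$
\end{lemma}

\begin{proof}
Let $\omega\ge0$ be a Lipschitz function with compact support in $\RS$. Assume that it is constant on each disc over $|z|\ge\rho$, and that $\omega(o)$ is the largest of these constants. For a nonempty finite subset $I$ of a fibre put
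$$
g_I=\Bigl(\min_{\zeta\in I}\omega(\zeta)-\max_{\zeta\notin I}\omega(\zeta)\Bigr)_+ .
$$
Then $\omega(\zeta)=\sum_{I\ni\zeta}g_I$, and at each $z$ the sets $I$ with $g_I>0$ are nested. For large $m$ they have at most $m$ elements. Regard them as divisors with $j=0$, and put $\phi_I=\tr_{W_I}\sigma$.

Each $\phi_I$ is locally subharmonic. A partition of unity therefore gives
\begin{equation}\label{test}
\int\sum_I\nabla(\chi g_I)\cdot\nabla\phi_I\le0
\end{equation}
for every Lipschitz $\chi\ge0$ with compact support in $\C$. For $|z|\ge\rho$ the $g_I$ are constant, and each $I$ with $g_I>0$ contains the principal sheet. By \eqref{top} and \eqref{schwarz},
$$
\sum_Ig_I\phi_I\le-\Bigl(\omega(o)-\frac1m\sum_{\pi(\zeta)=\infty}\omega(\zeta)\Bigr)\log|z|+\mathcal O(1).
$$
In \eqref{test} take $\chi=(1-L^{-1}\log^+|z/\rho|)_+$ and let $L\to\infty$. We obtain
$$
\omega(o)-\mathcal O(1/m)\le-\frac1{2\pi}\int_{|z|\le\rho}\sum_I\nabla g_I\cdot\nabla\phi_I .
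$$
At almost every $z$ only the sets with $g_I>0$ contribute. As they are nested, there is an injection $\zeta\mapsto i(\zeta)$ that maps each of them onto $J(W_I)$. By \eqref{pivot} the integrand equals $\sum_\zeta\nabla\omega(\zeta)\cdot\nabla h_{i(\zeta)}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\liminf_{s\to\infty}\cE(\rho)\ge\omega(o)^2/\cD(\omega).
\end{equation}

Let $D\ni o$ be a smoothly bounded, relatively compact domain whose boundary avoids $\pi^{-1}(\infty)$. Let $G_D=\log|z|+\kappa_D+\mathcal O(1/z)$ be its Green function with pole at $o$, extended by zero. Near each of the finitely many points of $D$ over infinity, cut off the $\mathcal O(1/z)$ term of $G_D$ in the annulus $\rho/2<|z|<\rho$, and continue by a constant to $|z|\ge\rho$. For the resulting $\omega$, both $\omega(o)$ and $\cD(\omega)$ equal $\log\rho+\kappa_D+o(1)$. Insert this in \eqref{cs}. As $D$ exhausts $\RS$, $\kappa_D$ increases to the constant $\av G_\rho-\log\rho$.
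\end{proof}

\subsection{From filtrations to functions on the Riemann surface}

Many branches may share one weight of $\sigma$, so $\cE(\rho)$ does not bound the Dirichlet integral of $v_0$. We replace the $v_j$ by averages of weights in which each weight is used only once. The difficulty is that only $m$ of the infinitely many vectors $e_j(y)$ can be independent. We must therefore select fewer than $m$ of them, consistently with the monodromy.

Let $\sigma_*$ be the value of $\sigma$ at a fixed point of $X$ over $z=r$. For $z\in\C\setminus\cA$ put
$$
\lambda(z)=\inf\{d(\sigma_x,\sigma_*):\ x\in X\text{ lies over }z\}.
$$
This function is locally Lipschitz, and $|\nabla\lambda|\le|\nabla\sigma|$ almost everywhere.

\begin{proposition}\label{key}
For $M\ge1$ and $0<\delta<1$ there is $\eta>0$, independent of $m$, with the following property. Suppose that $\sigma\le M$ over $|z|\le\rho$, and let
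$$
\Omega=\{z\notin\cA:\ |z|\le\rho,\ \lambda(z)<\eta\sqrt m\}.
$$
Then there are functions $q_j:\pi^{-1}(\Omega)\to[0,M]$, $j\ge0$, such that:
\begin{itemize}
\item[(a)] In each fibre, fewer than $m$ of the numbers $q_j(\zeta)$ are nonzero. Over a small neighbourhood in $\Omega$, the values of $q_j$ at two points of one sheet differ by at most the distance between the corresponding values of $\sigma$.
\item[(b)] $q_j\ge\min\{-v_j-\beta,M\}-\delta$ for $j=0,1$.
\item[(c)] For almost every $z\in\Omega$,
$$
\sum_{\zeta,j}|\nabla q_j(\zeta)|^2\le|\nabla\sigma|^2,\qquad
\sideset{}{^*}\sum_{\zeta,j}|\nabla q_j(\zeta)|^2+\sum_{h_i>0}|\nabla h_i|^2\le|\nabla\sigma|^2 .
$$
Here $\zeta$ runs over $\pi^{-1}(z)$. The star restricts the sum to those pairs whose gradient differs from the gradient of every other pair.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: one filtration.} Let $\tau\in\cB$ have trace zero and weights at most $M$. Fix $t<0$ and $0\le b<|t|m$. For a divisor with $|I|\le m$ put
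$$
\Psi(I)=\tr_{W_I}\tau-t|I| .
$$
By \eqref{submod} and \eqref{hermite},
\begin{gather}
\Psi(I\cup I')+\Psi(I\cap I')\le\Psi(I)+\Psi(I')\quad\text{if }|I\cup I'|\le m,\label{sub}\\
\Psi(I)=|t|m>b\quad\text{if }|I|=m .\label{barrier}
\end{gather}

Call $I$ \emph{$t$-low} if $\Psi(I)\le\Psi(I')$ for all divisors $I'\subset I$. Equivalently, the slopes \eqref{slope} of all pairs $W_{I'}\subsetneq W_I$ are at most $t$. By \eqref{sub},
\begin{equation}\label{low}
\Psi(I\cup I')\le\Psi(I')\quad\text{if $I$ is $t$-low and }|I\cup I'|\le m .
\end{equation}
Applying this twice shows that a union of two $t$-low divisors is $t$-low, provided it has at most $m$ elements. So each $I$ with $|I|\le m$ contains a largest $t$-low divisor $L_t(I)$. It increases with $t$. It minimizes $\Psi$ among the subdivisors of $I$, because every minimizer is $t$-low and hence lies in it.

Call $I$ \emph{reachable} if there is a chain of divisors $\emptyset=I_0\subset I_1\subset\dots\subset I_l=I$, with at most one element added at each step, along which $\Psi\le b$. By \eqref{barrier}, a reachable divisor has fewer than $m$ elements.

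If $I$ is $t$-low and reachable and $I'$ is reachable, then $I\cup I'$ is reachable. To see this, follow a chain to $I$, and then the divisors $I\cup I'_i$. By induction, each of these has at most $m$ elements, so it satisfies $\Psi\le b$ by \eqref{low}, and so it has fewer than $m$ elements. Consequently there is a largest $t$-low reachable divisor
$$
S=S(\tau,t,b).
$$
It has fewer than $m$ elements and increases with $t$ and $b$.

If $I$ is reachable, then so is $L=L_t(I)$. Indeed $\Psi(L)\le\Psi(L\cup I_i)$, and so $\Psi(L\cap I_i)\le\Psi(I_i)$ by \eqref{sub}. Hence $L_t(I)\subset S$. Applying this to $S\cup I$, and then using \eqref{sub}, we obtain for every reachable $I$
\begin{equation}\label{closed}
L_t(S\cup I)=S,\qquad\Psi(S\cap I)\le\Psi(I).
\end{equation}

\emph{Step 2: stability.} Fix an integer $\nu\ge55(M+1)/\delta$ and put $\eta=\delta/\nu^2$. For $0\le k\le\nu$ let
$$
t_k=-\delta+\frac{k\delta}{2\nu},\qquad b_k=\Bigl(1+\frac k\nu\Bigr)\frac{\delta m}5,\qquad S_k(\tau)=S(\tau,t_k,b_k).
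$$
Note that $b_k<|t_k|m$.

Let $\tau,\tau'$ be as in Step 1, with $d(\tau,\tau')\le\eta\sqrt m$. By \eqref{trlip} their traces on any subspace differ by at most $\eta m\le b_{k+1}-b_k$. So $I=S_k(\tau')$ is reachable for $(\tau,t_{k+1},b_{k+1})$. Put $I'=I\cap S_{k+1}(\tau)$. By \eqref{closed}, and because $I$ is $t_k$-low for $\tau'$,
$$
t_{k+1}|I\setminus I'|\le\tr_{W_I}\tau-\tr_{W_{I'}}\tau\le t_k|I\setminus I'|+2\eta m .
$$
This means that
\begin{equation}\label{near}
|S_k(\tau')\setminus S_{k+1}(\tau)|\le4m/\nu .
\end{equation}

The divisors $S_k(\sigma_*)$ increase and have fewer than $m$ elements. So we can fix $k$ with $0<k<\nu$ and $|S_{k+1}(\sigma_*)\setminus S_{k-1}(\sigma_*)|\le3m/\nu$.

Now let $\tau,\tau'$ both lie within $\eta\sqrt m$ of $\sigma_*$, and put $S=S_k(\tau)$, $S'=S_k(\tau')$. Two applications of \eqref{near} give $|S'\setminus S|\le11m/\nu$. For the parameters $(\tau,t_k,b_k)$ we have $\Psi(S)\le0$, and adding one element raises $\Psi$ by at most $M+1$. Since $11(M+1)m/\nu\le b_k$, the divisor $S\cup S'$ is reachable. By \eqref{closed} and symmetry,
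\begin{equation}\label{common}
L_{t_k}(S\cup S')=S\ \text{ for }\tau,\qquad L_{t_k}(S\cup S')=S'\ \text{ for }\tau' .
\end{equation}

\emph{Step 3: the functions.} For $\tau=\sigma_x$ let $q_j(y)$ be the length of the interval
$$
\{t\in[-M,t_k]:\ (y,j)\in L_t(S_k(\tau))\}.
$$
The construction commutes with deck transformations. So it defines functions on $\pi^{-1}(\Omega)$, with fewer than $m$ nonzero values in each fibre.

Each point of $\Omega$ has a neighbourhood with a lift on which $\sigma$ stays within $\eta\sqrt m$ of $\sigma_*$. Let $\tau,\tau'$ be two values of $\sigma$ there, and $\epsilon=d(\tau,\tau')$. Slopes are $1$-Lipschitz, so a divisor that is $t$-low for $\tau$ is $(t+\epsilon)$-low for $\tau'$. If $t+\epsilon\le t_k$, then by \eqref{common} the divisor $L_t(S)$ for $\tau$ lies in the divisor $L_{t+\epsilon}(S')$ for $\tau'$. With the symmetric statement, this proves (a).

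If $v_j+\beta\le t\le t_k$ on the branch $y$, then $\{(y,0),\dots,(y,j)\}$ is $t$-low and is reachable for $(\tau,t_k,b_k)$. So it lies in $L_t(S_k(\tau))$. This proves (b).

For (c), group the pairs in one fibre with $0<q_j(\zeta)<t_k+M$ into blocks according to the value $q_j(\zeta)=t_k-t$. Such a block is $I^+\setminus I^-$, where $I^\pm=L_{t\pm0}(S)$. By continuity in $t$, both $I^+$ and $I^-$ minimize $\Psi$ at the parameter $t$ among the subdivisors of $S$. By \eqref{pivot}, for every pair in the block,
\begin{equation}\label{block}
t_k-q_j(\zeta)=t=\frac1{|J|}\sum_{i\in J}h_i,\qquad J=J(W_{I^+})\setminus J(W_{I^-}).
\end{equation}
The set $J$ has as many elements as the block, and different blocks give disjoint sets $J$.

Two Lipschitz functions have equal gradients almost everywhere on the set where they coincide. There are only countably many possible identities \eqref{block}, so at almost every $z$ we may differentiate those that hold at $z$. Likewise the pairs outside the blocks have zero gradient almost everywhere. The first inequality in (c) now follows from the Cauchy--Schwarz inequality. A nonzero term of the starred sum comes from a block with one element. It equals $|\nabla h_i|^2$ for a weight $h_i=t<0$. This gives the second inequality.
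\end{proof}

We also need an approximation property. Call $q\ge0$ on $\RS_\rho$ \emph{tame} if it is bounded, has $\cD_\rho(q)<\infty$, has a bounded number of nonzero values in each fibre, and is locally Lipschitz in $z$ uniformly over the sheets. Since $\cA$ has capacity zero, there are Lipschitz functions $0\le\chi_k(z)\le1$ that vanish near $\cA$, tend to $1$ off $\cA$, and have Dirichlet integrals tending to zero. For tame $q$, the functions
\begin{equation}\label{tame}
\chi_k\cdot(q-1/k)_+
\end{equation}
have compact support in $\RS_\rho$. They converge to $q$ pointwise and in the Dirichlet norm. The functions $\min\{p_j,c\}$ are tame.

\section{Asymptotics of Hermite--Pad\'e approximants}\label{s4}

\subsection{The limit $s\to\infty$}

In this subsection $\RS$ is hyperbolic, and therefore has infinitely many sheets.

Let $q$ be Lipschitz with compact support in $\RS_\rho$. No condition is imposed on the boundary circles. We claim that
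\begin{equation}\label{green}
|\cD_\rho(q,G)-\av q_\rho|\le\frac C\rho\,\cD_\rho(q)^{1/2},\qquad\cD_\rho(G)\le\av G_\rho+o(1),
\end{equation}
where $C$ does not depend on $\rho\ge r$, and $o(1)$ refers to $\rho\to\infty$.

Indeed, let $\widetilde G$ be $G-\log|z|$ on the principal sheet and $G$ on the other discs over $|z|\ge r$. It is harmonic in these discs. Its total Dirichlet integral is finite because $\cD(\min\{G,T\})\le T$ for every $T$. So its total Dirichlet integral over $|z|\ge\rho$ is $\mathcal O(\rho^{-2})$. By Green's formula, $\av q_\rho-\cD_\rho(q,G)$ is the Dirichlet product of $\widetilde G$ with the harmonic extension of $q$ to the discs over $|z|\ge\rho$. The Dirichlet integral of that extension is at most an absolute constant times that of $q$ over $\rho/2<|z|<\rho$. This proves the first inequality. The second follows by taking $T=\sup_{\RS_\rho}G$.

Let $H_\rho$ be the completion of these functions $q$ in the norm $\cD_\rho^{1/2}$. By \eqref{green} and the Poincar\'e inequality, $H_\rho$ embeds continuously in the local Sobolev space of $\RS_\rho$, and \eqref{green} holds on $H_\rho$. By \eqref{tame} it contains all tame functions. In particular,
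\begin{equation}\label{mean}
|\av q_r|\le C\,\cD_r(q)^{1/2},\qquad q\in H_\rho,\quad\rho\ge r .
\end{equation}

\begin{theorem}\label{T3}
For any sequence of limit maps with $s\to\infty$ we have $v_0\to-G$ and $v_1\to0$, locally uniformly in $\RS^*$.
\end{theorem}

\begin{proof}
It is enough to find a subsequence with these limits, so we pass to subsequences freely.

\emph{Step 1: compactness.} By \eqref{top} the functions $mU$ are bounded in $\Lloc(\C)$, so $U\to0$ in $\Lloc$. Suppose that for some $c>0$, along a subsequence,
\begin{equation}\label{impossible}
\limsup_{s\to\infty}\ \max_Kv_0\le-2c\quad\text{for every compact }K\subset\RS^*.
\end{equation}
Then $\min\{p_0,c\}\to c$ in $\Lloc$. By Lemma~\ref{gap} these functions are bounded in $H_r$. So the constant $c$ belongs to $H_r$, which contradicts \eqref{mean}. Thus \eqref{impossible} cannot occur.

In particular, we may assume that $v_0$ converges in $\Lloc$ to a subharmonic function, so that its circular means converge. By Lemma~\ref{upper}, $\beta$ and each $\cE(\rho)$ are bounded. By \eqref{grad}, $|\nabla\sigma|$ is locally bounded in $\C\setminus\cA$, uniformly in $s$. We may therefore assume that $\beta\to\beta_\infty$, and that
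$$
v_j+\beta\to g_j\quad\text{locally uniformly in }\RS^*,\qquad j=0,1 .
$$
The functions $g_j$ are at most $\beta_\infty$ and extend subharmonically to $\RS$. Since \eqref{impossible} fails, $\sup g_0=\beta_\infty$. By \eqref{schwarz}, $g_0\le-\log|z|+\mathcal O(1)$ near $o$.

Put $a(\rho)=-\av{g_0}_\rho$. Lemmas~\ref{upper} and~\ref{lower} give
\begin{equation}\label{twosided}
\av G_\rho-o(1)\le\limsup_{s\to\infty}\cE(\rho)\le a(\rho).
\end{equation}
Here and below, $o(1)$ depends only on $\rho$ and tends to zero as $\rho\to\infty$.

\emph{Step 2: comparison with $G$.} Fix $\rho$ and $\delta$. Choose $M\ge1$ so that, for all $s$, we have $\sigma\le M$ over $|z|\le\rho$ and $-v_0-\beta\le M$ on the principal circle $|z|=\rho$. Apply Proposition~\ref{key}, and put
$$
\chi=\Bigl(1-\frac{\lambda}{\eta\sqrt m}\Bigr)_+ .
$$
The function $\lambda$ is locally bounded uniformly in $s$. So $\chi\to1$ locally uniformly, and $\Omega$ eventually contains any compact subset of $\{|z|\le\rho\}\setminus\cA$.

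The functions $\chi q_j$, extended by zero, are tame. Each fibre carries fewer than $m$ nonzero values and $|\nabla\chi|^2\le|\nabla\sigma|^2/(\eta^2m)$. Hence
$$
\cD_\rho(\chi q_j)\le2(1+M^2/\eta^2)\,\cE(\rho),
$$
which is bounded in $s$. So along a subsequence, for $j=0,1$, the functions $q_j$ converge locally uniformly to some $q_j^\infty\in H_\rho$. Their gradients, extended by zero, converge weakly in $L^2(\RS_\rho)$. Properties (b) and (c) give
$$
\av{q_0^\infty}_\rho\ge a(\rho)-\delta,\qquad\cD_\rho(q_0^\infty)\le a(\rho).
$$

For $z\in\Omega$ define
$$
\Xi(z)=\sum_\zeta|\nabla q_0(\zeta)-\nabla G(\zeta)|^2+\Bigl(|\nabla\sigma|^2-\sum_\zeta|\nabla q_0(\zeta)|^2\Bigr).
$$
By (c), the term in parentheses is at least $\sum_\zeta\sum_{j\ge1}|\nabla q_j(\zeta)|^2$. Expanding the square and using \eqref{green} and \eqref{twosided}, we obtain
\begin{align*}
0\le\limsup_{s\to\infty}\frac1{2\pi}\int_\Omega\Xi
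&\le a(\rho)-2\cD_\rho(q_0^\infty,G)+\cD_\rho(G)\\
&\le\av G_\rho-a(\rho)+2\delta+\frac{2C}\rho\sqrt{a(\rho)}+o(1).
\end{align*}
Here $\delta$ is arbitrary. Together with \eqref{twosided}, this gives
\begin{equation}\label{equality}
a(\rho)=\av G_\rho+o(1),\qquad\limsup_{s\to\infty}\frac1{2\pi}\int_\Omega\Xi\le2\delta+o(1).
\end{equation}

\emph{Step 3: the limit of $v_0$.} By \eqref{equality} we can choose a sequence of triples $(\rho,\delta,s)$, with $\rho\to\infty$, $\delta\to0$ and $s\to\infty$, along which the integrals of $\Xi$ are summable and $\Omega$ eventually contains each compact subset of $\C\setminus\cA$. Then $\Xi\to0$ almost everywhere.

The function $2z\,\partial G/\partial z$ is holomorphic on $\RS$. It equals $1$ at $o$ and $0$ at the other points over infinity. By analytic continuation, none of its branches vanishes identically and no two coincide. So for almost every $z$ the gradients $\nabla G(\zeta)$, $\zeta\in\pi^{-1}(z)$, are nonzero, distinct and square summable. Each of them is then at a positive distance from the others and from $0$.

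Take such a point $z$ with $\Xi(z)\to0$. The family $(\nabla q_j(\zeta))_{\zeta,j}$ converges in $\ell^2$, to $\nabla G(\zeta)$ for $j=0$ and to zero for $j\ge1$. Also $|\nabla\sigma|^2\to\sum_\zeta|\nabla G(\zeta)|^2$. Every pair $(\zeta,0)$ therefore belongs eventually to the starred sum in (c). It follows that
$$
\sum_{h_i>0}|\nabla h_i|^2\to0 .
$$
This sum dominates $|\nabla(v_0+\beta)_+|^2$ almost everywhere. By bounded convergence, $(g_0)_+$ is constant. It vanishes near $o$, so $g_0\le0$. Hence $\beta_\infty=0$.

The minimality of the Green function now gives $g_0\le-G$. The subharmonic function $g_0+G\le0$ extends across $o$, and its value there is $\lim_{\rho\to\infty}(\av G_\rho-a(\rho))=0$. By the maximum principle, $g_0=-G$.

\emph{Step 4: the limit of $v_1$.} We have $g_1\le0$. If $g_1\not\equiv0$, then $g_1\le-\epsilon$ on the principal circle $|z|=r$, for some $0<\epsilon<1$. In Step 2 we then have $\av{q_1^\infty}_r\ge\epsilon-\delta$ by (b), while $\cD_r(q_1^\infty)\le2\delta+o(1)$ by \eqref{equality}. For small $\delta$ and large $\rho$ this contradicts \eqref{mean}.
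\end{proof}

\subsection{Proof of Theorem~\ref{T1} and Corollary~\ref{C1}}

We use a standard fact \cite[\S2.7]{Azarin}. If subharmonic functions converge in $\Lloc$, then the part of a compact set where they differ from the limit by more than a fixed amount can be covered by discs whose sum of radii tends to zero.

Put $\theta=\varepsilon/4$. By Theorem~\ref{T3} and \eqref{top} there is $s_0$ such that, for $s\ge s_0$, every limit map satisfies $|v_0+G|<\theta/2$, $v_1>-\theta/2$ and $U<\theta/2$ on $K$. Fix such an $s$. Every sequence of indices $n$ has a subsequence that produces a limit map. Hence the coefficients in \eqref{taylor} satisfy, essentially on $K$,
$$
\Bigl|\frac1N\log|a_0|+G\Bigr|<\theta,\qquad\max\{|a_0|,|a_1|\}>e^{-\theta N},\qquad\sum_j|a_j|<e^{\theta N}.
$$
This contains (i). Since $G>8\theta$ on $K$, we have $|a_0|<e^{-7\theta N}$, and therefore $|a_1|>e^{-\theta N}$.

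On the circle $|t|=e^{-4\theta N}$ the term $a_1t$ has modulus greater than $e^{-5\theta N}$. The other terms of \eqref{taylor} add up to at most $2e^{-7\theta N}$. By Rouch\'e's theorem, for large $n$ there is exactly one root $t$ inside this circle. It satisfies $|a_0|=|a_1t|\,(1+\mathcal O(e^{-2\theta N}))$, which gives (ii). Theorem~\ref{T1} is proved.

For the corollary, choose $\delta$ small and let $K$ be the union of the lifts of the paths $\Gamma+b$, $|b|\le\delta$. Decrease $\varepsilon$ so that Theorem~\ref{T1} applies and the error of the $N$-th partial sum of \eqref{series} is $o(e^{-\varepsilon N})$ for $|z-z_0|\le\delta$. The set of $b$ for which $\Gamma+b$ meets a given disc of radius $t\le1$ has area $\mathcal O(t)$. So, outside a set of $b$ of area $o(1)$, statement (ii) holds along the whole lift of $\Gamma+b$. The root in (ii) is simple and isolated, so it forms one analytic branch along the path. At $z_0+b$ it is the root closest to the partial sum. \qed

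\subsection{Proof of Theorem~\ref{T2}}

Vi\`ete's formulas for the reciprocals of the roots of \eqref{taylor} give
\begin{equation}\label{viete}
\err_{n,s}\le s\,|a_0/a_j|^{1/j},\qquad1\le j\le s .
\end{equation}
If $f$ has finitely many branches, then $v_0\equiv-\infty$ for large $s$ by Proposition~\ref{limit}, while $v_s=U\not\equiv-\infty$. The theorem follows from \eqref{viete}.

Now let $f$ have infinitely many branches. By \eqref{viete} and the argument of the previous subsection, it is enough to find an absolute constant $L$ such that $v_{2L}-v_0\to+\infty$ uniformly on $K$, for every sequence of limit maps with $s\to\infty$.

We have $v_0\to-\infty$ locally uniformly. Otherwise a subsequence would converge to a nonpositive subharmonic function, nonconstant by \eqref{schwarz}, and a parabolic surface carries none. Put $c=-\av{v_0}_r\to\infty$. The subharmonic functions $v_0/c$ are relatively compact in $\Lloc$, so $\av{v_0}_\rho=\mathcal O(c)$ for each $\rho$. By Lemma~\ref{upper} and \eqref{grad}, $|\nabla\sigma|=\mathcal O(\sqrt c)$ on compact sets. Thus on compact sets every $v_j$ has oscillation $o(c)$, and
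$$
v_0=-c+o(c),\qquad U=o(c).
$$

We claim that $v_{2L}\ge-2c/3$ on $K$ for large $s$. If not, then along a subsequence $p_j\ge c/2$ for all $j\le2L$ on the annulus $r\le|z|\le er$ of the principal sheet. By Lemma~\ref{gap} there is $j$ with $L\le j<2L$ such that $\omega=\min\{p_j,c/2\}$ satisfies $\cD(\omega)\le c/L$. Since $p_0\ge\dots\ge p_j$, the function $\omega$ has at most $m/L$ nonzero values in each fibre. Put
$$
\psi=\min\{p_0,2c\}=U-v,\qquad v=\max\{v_0,U-2c\},\qquad\chi=(1-\log^+|z/r|)_+ .
$$
Then $\cD(\psi)\le4c$, the function $v$ is subharmonic, and the Riesz mass of $U$ in $\C$ is at most $1/m$. Approximating $\chi\omega$ as in \eqref{tame}, we get
\begin{equation}\label{par}
\cD(\chi\omega,\psi)\ge-\frac1{2\pi}\int_{\RS^*}\omega\,\Delta U\ge-\frac c{2L}.
\end{equation}

On each annulus over $r\le|z|\le er$ let $\overline\omega$ be the mean of $\omega$, and write
$$
\nabla(\chi\omega)=\chi\nabla\omega+(\omega-\overline\omega)\nabla\chi+\overline\omega\,\nabla\chi .
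$$
By the Poincar\'e and Cauchy--Schwarz inequalities, the first two terms contribute at most $Cc/\sqrt L$ to $\cD(\chi\omega,\psi)$, with an absolute constant $C$.

On each annulus the third term contributes $\overline\omega$ times the increment of the circular mean of $v-U$ from $r$ to $er$. The mean of $U$ does not decrease. By convexity of circular means and \eqref{top}, the increment is therefore at most $1/m$ on every sheet. On the principal annulus $v=v_0$ and $\overline\omega=c/2$, and there the increment is at most $-s/m$ by \eqref{schwarz}. The sum of all the $\overline\omega$ is at most $cm/(2L)$. Comparing with \eqref{par}, we find
$$
\frac s{2m}\le\frac1L+\frac C{\sqrt L}.
$$
This is false for a large absolute constant $L$. The claim follows, and with it the theorem. \qed

\subsection{Proof of Proposition~\ref{P1}}

Exhaust $\RS$ by smoothly bounded Runge domains $D_1\Subset D_2\Subset\cdots$ containing $o$ and $\zeta$. Let $G_k\le G$ be the Green function of $D_{k+1}$ with pole at $o$, and $G_k^*$ its conjugate.

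On an open Riemann surface there are holomorphic differentials with prescribed periods \cite[\S28]{Forster}. So $\exp(-N(G_k+iG_k^*))$ becomes single-valued on $D_{k+1}$ after multiplication by a factor whose modulus is bounded above and below independently of $N$. By Runge's theorem \cite[\S\S25--26]{Forster} we can approximate the product on $\overline{D_k}$ by holomorphic functions on $\RS$ that keep the zero of order $N$ at $o$.

Choosing $N_1<N_2<\cdots$ large enough, we obtain holomorphic functions $F_k$ on $\RS$ that vanish at $o$ to order at least $N_k$ and satisfy
$$
\sup_{D_k}|F_k|\le2^{-k},\qquad|F_k(\zeta)|\ge e^{-N_k(G(\zeta)+1/k)},\qquad|F_{k+1}(\zeta)|\le\tfrac14|F_k(\zeta)| .
$$
Put $F=\sum\pm F_k$. The first $N_k$ coefficients of $F$ depend only on the first $k-1$ signs. Choose the $k$-th sign so that the $k$-th partial sum at $\zeta$ differs from $T_{N_k}(c_0,\dots,c_{N_k-1})$ by at least $|F_k(\zeta)|$. Then $F(\zeta)$ differs from this value by at least $\frac23|F_k(\zeta)|$. \qed

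\end{document}
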